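# The Type I Problem for Groups Acting on Trees and Buildings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nebbia conjectured in 1999 that a closed group of automorphisms of a locally finite tree is CCR, and therefore of type I, if it is transitive on the ends of the tree. We prove this conjecture by means of noncommutative algebra. The Hecke algebras of such a group have a positive involution and linear growth, and we realize each of them as a corner of a finitely generated algebra with the same two properties. It follows that they are Noetherian and finite over their centers, and that the irreducible representations of the group are uniformly admissible. We then prove the CCR property in arbitrary rank, for every totally disconnected locally compact group with a Cartan decomposition. This covers all closed strongly transitive groups of automorphisms of locally finite Euclidean buildings.

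**Contents.** 1. Introduction. 2. Background. 3. The algebraic structure of $\mathcal H(G,U)$ in rank one. 4. A spanning theorem in arbitrary rank. 5. Consequences of the spanning theorem. 6. Examples.

## 1. Introduction

### 1.1. An overview of the results

Groups of type I are the locally compact groups for which harmonic analysis reduces to the study of irreducible unitary representations. The usual way to prove that a group $G$ is of type I is to show that it is *CCR*, meaning that $L^1(G)$ acts by compact operators in every irreducible unitary representation. For a totally disconnected locally compact (t.d.l.c.) group, this amounts to showing that those representations are *admissible*: every compact open subgroup has a finite-dimensional space of fixed vectors.

Bernstein [2] proved this for reductive $p$-adic groups, and Ol'shanskii [12] for the automorphism group of a regular tree. Nebbia [11] proposed a common generalization of the latter result and the rank one case of the former.

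**Problem 1.1 (Nebbia's conjecture).** Let $T$ be a locally finite tree with at least three ends, and let $G$ be a closed subgroup of $\operatorname{Aut}(T)$ acting transitively on the set of ends $\partial T$. Show that $G$ is CCR.

Amann [1] and Ciobotaru [7] treated groups with Tits' independence property. Semal [13, 14] treated groups with weaker independence properties, as well as the groups classified by Radu. The necessity of transitivity was studied by Nebbia and by Houdayer and Raum [8], who formulated the type I conjecture for trees. Caprace, Kalantar and Monod [4] established it: a closed non-amenable group of type I acting minimally on $T$ is $2$-transitive on $\partial T$. These are the closest results known to us. The positive ones all use algebraicity or additional information on the fixators of subtrees. Neither is available in general, since the groups in Problem 1.1 have not been classified.

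We solve the problem using only the following consequence of transitivity.

**Definition 1.2.** A t.d.l.c. group $G$ has a *Cartan decomposition of rank $d$* if $G=\Omega M\Omega$, where $\Omega$ is compact and $M$ is a subgroup such that

1. $M$ has a compact normal subgroup $M_0$ with $M/M_0\cong\mathbb Z^d$, and
2. $M$ is undistorted: the norm of the image of $a\in M$ in $\mathbb Z^d$ is at most a constant times the word length of $a$ in $G$.

Word length is taken with respect to a compact generating set, which exists by (1).

**Theorem 1.3 (Admissibility Theorem).** *If $G$ has a Cartan decomposition, then all irreducible unitary representations and all irreducible smooth representations of $G$ are admissible. In particular, $G$ is CCR and of type I.*

No Iwahori factorization of small subgroups is assumed. Some restriction on $M$ is needed, since the discrete Heisenberg group is not of type I. Polynomial growth of the number of double cosets is not enough either, as Section 6.3 shows.

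In rank one we obtain much more. Write $\mathcal H(G,U)$ for the Hecke algebra of a compact open subgroup $U$.

**Theorem 1.4 (Finiteness Theorem).** *Suppose that $G$ has a Cartan decomposition of rank at most one, and let $U$ be a compact open subgroup.*

1. *The algebra $\mathcal H(G,U)$ is finitely generated, semiprime and Noetherian, and is a finite module over its center. The center is finitely generated, reduced, and of Krull dimension at most one.*
2. *There is a constant $C(U)$ such that $\dim E^U\le C(U)$ for every irreducible unitary or irreducible smooth representation $E$ of $G$.*

For reductive $p$-adic groups, the corresponding finiteness statements are due to Bernstein [2, 3]. We do not prove the uniform bound (2) in rank $d\geq2$.

**Corollary 1.5.** *Nebbia's conjecture is true. Moreover, for a closed non-amenable group $G$ acting minimally on a locally finite tree $T$, the following are equivalent:*

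1. *$G$ is transitive on $\partial T$;*
2. *every $\mathcal H(G,U)$ is a finite module over its center;*
3. *$G$ is CCR;*
4. *$G$ is of type I.*

**Corollary 1.6.** *Every closed, type-preserving, strongly transitive group of automorphisms of a locally finite Euclidean building is CCR.*

The building may be reducible, so products of trees are included. Thick irreducible buildings of dimension at least two with such a group are known to be of Bruhat–Tits type [5]. Our proof uses no classification.

### 1.2. From orthogonal matrix polynomials to Hecke algebras

The method comes from the work of Casper and Yakimov on the matrix Bochner problem [6]. They study an analytically defined algebra of differential operators in four steps. An inner product supplies a positive involution, so the algebra is semiprime. A dimension count gives Gelfand–Kirillov dimension at most one. Finite generation is established by a separate argument. The Small–Stafford–Warfield theorem [16] then makes the algebra finite over its center, after which localization produces matrix algebras.

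Section 3 carries out these steps for Hecke algebras. The only difficulty is finite generation. Bernstein's argument [2] needs arbitrarily small subgroups that are both normal in a fixed compact open subgroup and compatible with translations, and we do not have them. We instead place $\mathcal H(G,U)$ inside a finitely generated subalgebra of a larger Hecke algebra, where the theorem of Small, Stafford and Warfield applies.

In higher rank that theorem is unavailable. Section 4 proves a weak form of Bernstein's decomposition of the Hecke algebra, with commutative pieces that lie outside $\mathcal H(G,U)$. In Section 5 we localize over these pieces and again obtain a polynomial identity from a growth estimate. The use of multiplicities there follows standard practice in Gelfand–Kirillov dimension theory [9]. Section 3 is independent of Sections 4 and 5, and together with Section 6.1 it already solves Problem 1.1.

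### 1.3. Notation

- Algebras and representations are complex. *Affine* means finitely generated as an algebra.
- $G=\Omega M\Omega$ is a group as in Definition 1.2. The image of $a\in M$ in $\mathbb Z^d$ is $\bar a$, and $\|\cdot\|$ is the $\ell^1$-norm.
- We fix a compact symmetric neighborhood of $1$ that generates $G$, and write $G_n$ for its $n$-th power. Every compact set lies in some $G_n$.
- For a compact subgroup $K$, the Haar probability measure on $K$ is $e_K$.

## 2. Background

### 2.1. Hecke algebras

Let $\mathcal M(G)$ be the convolution algebra of compactly supported complex measures on $G$. We identify $g\in G$ with its Dirac measure. This algebra has the involution $\mu^*(Z)=\overline{\mu(Z^{-1})}$. For a compact open subgroup $U$, put
$$\mathcal H(G,U)=e_U\mathcal M(G)e_U,\qquad \mathcal H(G)=\bigcup_U\mathcal H(G,U).$$
The elements $e_Uge_U$, one for each double coset, form a basis of $\mathcal H(G,U)$. If a probability measure $\mu$ is supported in $UgU$, then
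$$e_U\mu e_U=e_Uge_U.\tag{2.1}$$

A representation is *smooth* if every vector has an open stabilizer. The algebra $\mathcal M(G)$ acts on smooth and on unitary representations. In the smooth case, $\mu v$ lies in the span of the vectors $gv$ with $g\in\operatorname{supp}\mu$.

We use two standard forms of Schur's lemma.

- If $E$ is irreducible and smooth and $E^U\ne0$, then $E^U$ is a simple $\mathcal H(G,U)$-module. Its endomorphisms are scalars, because its dimension is countable.
- If $(\pi,\mathfrak H)$ is irreducible and unitary, then $\pi(\mathcal H(G,U))$ is weakly dense in the algebra $B(\mathfrak H^U)$ of bounded operators.

If $\mathfrak H$ is admissible, then $\mathcal H(G)$ acts on it by operators of finite rank. Since $\mathcal H(G)$ is dense in $L^1(G)$, admissibility of all irreducible unitary representations implies the CCR property, and hence type I.

### 2.2. Growth of double cosets

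**Lemma 2.1.** *Let $U$ be a compact open subgroup.*

1. *There is an integer $\kappa$, independent of $U$, such that for $n\geq1$ every $g\in G_n$ equals $\omega a\omega'$ with $\omega,\omega'\in\Omega$, $a\in M$ and $\|\bar a\|\le\kappa n$.*
2. *The set $G_n$ meets $O(n^d)$ double cosets of $U$.*
3. *The measures $e_U\omega$ and $\omega e_U$, for $\omega\in\Omega$, are finite in number. For every sufficiently small open subgroup $N\subseteq U$, they satisfy $e_U\omega e_N=e_U\omega$ and $e_N\omega e_U=\omega e_U$.*

*Proof.* If $g=\omega a\omega'\in G_n$, then $a$ has word length at most $n+O(1)$. So (1) follows from the undistortion of $M$. The compact sets $\Omega M_0$ and $\Omega$ meet only finitely many left and right cosets of $U$. This gives (2) and the first part of (3). For the rest, take $N$ inside the finitely many groups $\omega^{\mp1}U\omega^{\pm1}$. ∎

### 2.3. Tidy subgroups

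The following lemma is due to Willis [18]. We include its proof.

**Lemma 2.2.** *Let $a\in G$. Every compact open subgroup $U$ contains an open subgroup $V$ such that $(e_Vae_V)^n=e_Va^ne_V$ for all $n\ge1$.*

*Proof.* For $I\subseteq\mathbb Z$ put $U_I=\{x:a^kxa^{-k}\in U\text{ for all }k\in I\}$. Then $a^{-j}U_Ia^j=U_{I+j}$.

The compact groups $U_{[0,m]}$ decrease to $P=U_{[0,\infty)}$. So one of them, $V=U_{[0,m]}$, lies in the open set $PU_{\{-1\}}$. Hence $V=PU_{[-1,m]}$.

Conjugating this identity gives $U_{[-n,m-n]}=U_{[-n,\infty)}U_{[-n-1,m-n]}$. Thus any $z\in U_{[-n,m]}$ can be written as $z=yz'$ with $y\in U_{[-n,\infty)}\subseteq P$ and $z'\in U_{\{-n-1\}}$. As $z'=y^{-1}z$, we get $z'\in U_{[-n-1,m]}$. By induction, $V=PU_{[-n,m]}$ for all $n$. By compactness, $V=PQ$ with $Q=U_{(-\infty,m]}$.

Since $aPa^{-1}\subseteq P$ and $a^{-1}Qa\subseteq Q$, we have $aVa^n\subseteq Va^{n+1}V$. The lemma follows from (2.1) by induction. ∎

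In Section 4 we also need the theory of flat groups. A compact open subgroup $V$ is *minimizing* for $a$ if the index $[V:V\cap a^{-1}Va]$ is as small as possible. Put $V_a=\bigcap_{n\ge0}a^{-n}Va^n$.

**Theorem 2.3 (Willis [19, 20], Shalom and Willis [15]).** *There are a compact open subgroup $V\supseteq M_0$, nonzero homomorphisms $\rho_1,\dots,\rho_q:\mathbb Z^d\to\mathbb Z$, and integers $s_j>1$, such that for all $a\in M$,*
$$V=V_aV_{a^{-1}},\qquad [V:V\cap a^{-1}Va]=\prod_j s_j^{\max(0,\rho_j(\bar a))}.$$

This combines three published results, as follows. By [15, §4], a group of automorphisms has a common minimizing subgroup if it has a normal subgroup that stabilizes a compact open subgroup, with finitely generated nilpotent quotient. This applies to $M_0\triangleleft M$. Elements of $M_0$ have minimal index $1$, so they normalize the common minimizing subgroup. Multiplying that subgroup by $M_0$ does not increase any of the indices, so we may assume it contains $M_0$. Minimizing subgroups are tidy [19], which gives the factorization. The index formula is the formula for the scale on a finitely generated flat group [20, §6], applied to the group generated by lifts of a basis of $\mathbb Z^d$.

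### 2.4. Growth of algebras and modules

**Theorem 2.4 (Small, Stafford and Warfield [16]).** *A semiprime affine algebra of Gelfand–Kirillov dimension at most one is Noetherian and is a finite module over its center.*

The center of such an algebra is affine, by the Artin–Tate lemma [10].

We also recall the Hilbert polynomial [9]. Let $\mathcal C$ be a commutative polynomial ring, and let $\mathcal C_n$ be the space of polynomials of degree at most $n$. Let $L\neq0$ be a $\mathcal C$-module generated by a finite set $F$. For large $n$, the function $\dim_{\mathbb C}\mathcal C_nF$ is a polynomial whose degree is the Krull dimension $\operatorname{Kdim}L$. We put $\operatorname{Kdim}0=-\infty$.

If $\operatorname{Kdim}L\le\delta$, then the *multiplicity*
$$\mu_\delta(L)=\lim_{n\to\infty}\delta!\,n^{-\delta}\dim_{\mathbb C}\mathcal C_nF$$
is a nonnegative integer independent of $F$. It is positive exactly when $\operatorname{Kdim}L=\delta$. Moreover,
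$$\mu_\delta(L)=\sum_{\mathfrak p}\operatorname{length}(L_{\mathfrak p})\,\mu_\delta(\mathcal C/\mathfrak p),\tag{2.2}$$
where $\mathfrak p$ runs over the primes of dimension $\delta$, that is, those with $\operatorname{Kdim}\mathcal C/\mathfrak p=\delta$.

## 3. The algebraic structure of $\mathcal H(G,U)$ in rank one

In this section $d\le1$. After enlarging $\Omega$, we have $G=\Omega\langle a\rangle\Omega$ for some $a\in M$.

### 3.1. The involution

**Lemma 3.1.** *Every $*$-subalgebra $\mathcal B$ of $\mathcal M(G)$ is semiprime.*

*Proof.* The left regular representation on $L^2(G)$ is a faithful $*$-representation of $\mathcal M(G)$. Hence $x^*x=0$ implies $x=0$. Suppose that $x\mathcal Bx=0$ with $x\in\mathcal B$. Then $(x^*x)^*(x^*x)=x^*(xx^*x)=0$, so $x^*x=0$ and $x=0$. ∎

### 3.2. $\mathcal H(G,U)$ is finite over its center

**Proposition 3.2.** *There is an affine $*$-subalgebra $\mathcal B\subseteq\mathcal H(G)$ of Gelfand–Kirillov dimension at most one, containing $e_U$, such that $\mathcal H(G,U)=e_U\mathcal Be_U$.*

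*Proof.* Choose an open subgroup $V\subseteq U$ that satisfies Lemma 2.2 and is small enough for Lemma 2.1(3). Put $h=e_Vae_V$. Let $\mathcal B$ be the $*$-subalgebra of $\mathcal H(G,V)$ generated by $e_V$, $e_U$, $h$, and the finitely many elements $e_U\omega$ and $\omega e_U$.

For $n\ge0$, with $h^0=e_V$, we have
$$e_U\,\omega a^n\omega'\,e_U=(e_U\omega)\,h^n\,(\omega'e_U).$$
The same formula holds for $a^{-n}$ with $h^*$ in place of $h$. So $\mathcal B$ contains a basis of $\mathcal H(G,U)$, and $e_U\mathcal Be_U=\mathcal H(G,U)$.

The generators of $\mathcal B$ are supported in some $G_\lambda$. A product of at most $n$ of them is bi-invariant under $V$ and supported in $G_{\lambda n}$. By Lemma 2.1(2), these products span a space of dimension $O(n)$. ∎

*Proof of Theorem 1.4.* By Lemma 3.1, Proposition 3.2 and Theorem 2.4, the algebra $\mathcal B$ is a finite module over its center $\mathcal Z$, and $\mathcal Z$ is affine. The corner $\mathcal H(G,U)=e_U\mathcal Be_U$ is a direct summand of the $\mathcal Z$-module $\mathcal B$. It is therefore a finite module over its affine central subalgebra $\mathcal Ze_U$.

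It follows that $\mathcal H(G,U)$ is affine and Noetherian, that it is finite over its center, and that its center is affine. It is semiprime by Lemma 3.1, so the center is reduced. The Krull dimension of the center equals its Gelfand–Kirillov dimension, which is at most one. This proves (1).

Suppose that $r$ elements generate $\mathcal H(G,U)$ over its center. Let $E$ be an irreducible smooth or unitary representation with $E^U\neq0$. The center acts on $E^U$ by scalars, so the image of $\mathcal H(G,U)$ has dimension at most $r$. In the smooth case this image is dense in the sense of Jacobson, and in the unitary case it is weakly dense. In both cases $(\dim E^U)^2\le r$, which proves (2). ∎

## 4. A spanning theorem in arbitrary rank

From now on $d$ is arbitrary, and $V$ is the subgroup of Theorem 2.3.

### 4.1. Cones

By a *cone* we mean the preimage in $M$ of a finitely generated submonoid of $\mathbb Z^d$ that lies in one closed orthant. The inverse of a cone is a cone. For $a,b$ in the same cone, $\|\overline{ab}\|=\|\bar a\|+\|\bar b\|$.

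**Lemma 4.1.** *The group $M$ is a finite union of cones $S$ with the following property. There are closed subgroups $P,Q\subseteq V$, both containing $M_0$, such that*
$$V=PQ,\qquad aPa^{-1}\subseteq P,\qquad a^{-1}Qa\subseteq Q\qquad(a\in S).$$

*Proof.* The kernels of the $\rho_j$ and the coordinate hyperplanes cut $\mathbb R^d$ into finitely many closed chambers. By Gordan's lemma, the preimage $S$ of each chamber is a cone. By Theorem 2.3, the function $s(a)=[V:V\cap a^{-1}Va]$ is multiplicative on $S$.

For $a,a'\in S$, the group $V\cap a^{-1}Va\cap(a'a)^{-1}V(a'a)$ has index at most $s(a)s(a')=s(a'a)$ in $V$. It must therefore equal $V\cap(a'a)^{-1}V(a'a)$. That is,
$$V\cap(a'a)^{-1}V(a'a)\subseteq a^{-1}Va.\tag{4.1}$$

Choose $b\in S$ with $\bar b$ in the interior of the chamber. Put $P=V_b$ and $Q=V_{b^{-1}}$. Then $V=PQ$, and both groups contain $M_0$.

If $a\in S$, then $b^na^{-1}\in S$ for large $n$. So (4.1) gives $aPa^{-1}\subseteq V$. Applying this to $b^ka$ for all $k\ge0$ gives $aPa^{-1}\subseteq P$. The statement for $Q$ follows by considering the opposite chamber. ∎

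### 4.2. Stabilization of double cosets

The next lemma replaces Lemma 2.2. It uses Dickson's lemma, which says that every subset of $\mathbb N^r$ has finitely many minimal elements.

**Lemma 4.2.** *Let $S$ be a cone. Let $P$ be a closed subgroup with $M_0\subseteq P\subseteq V$ and $aPa^{-1}\subseteq P$ for $a\in S$. Let $N$ be an open normal subgroup of $V$. Then there are finitely many triples $(a_0,B,X)$, where $a_0\in S$, $B\subseteq S$ is a cone, and $X$ is an open normal subgroup of $P$, such that:*

1. *$P\cap b^{-1}Xb=X$ for all $b\in B$;*
2. *for every $a\in S$ there are a triple and an element $b\in B$ with $a=a_0b$ and $a_0Xb\subseteq NaN$.*

*Proof.* Let $\sigma:P\to F=P/(P\cap N)$ be the quotient map. The group $F$ is finite. Define the *state* of $a\in S$ to be the subgroup
$$\Gamma_a=\{(\sigma(axa^{-1}),\sigma(x)):x\in P\}\subseteq F\times F.$$
There are finitely many states, so it is enough to treat the elements of one state $\Gamma$. Put
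$$F_1=\{f:(f,1)\in\Gamma\},\qquad F_2=\{f:(1,f)\in\Gamma\},\qquad X=\sigma^{-1}(F_2).$$
The second projection of $\Gamma$ is onto $F$. So $F_2$ is normal in $F$, and $X$ is open and normal in $P$. For $(f_1,f_2)\in\Gamma$, we have $f_1\in F_1$ if and only if $f_2\in F_2$. Hence, for $a$ of state $\Gamma$ and $x\in P$,
$$x\in X\iff\sigma(axa^{-1})\in F_1.\tag{4.2}$$

Let $B$ be the set of $b\in S$ satisfying (1). It is a monoid, and it contains $M_0$ because $X$ is normal in $P$. If $b$ and $bb'$ lie in $B$ and $b'\in S$, then $b'\in B$. Choose a surjection of monoids $\mathbb N^r\to\bar S$. By the last observation, the preimage of $\bar B$ in $\mathbb N^r$ is generated by its minimal nonzero elements. Thus $B$ is a cone.

By Dickson's lemma, there are finitely many elements $a_0$ of state $\Gamma$ such that every $a$ of state $\Gamma$ equals $a_0b$ for one of them, with $b\in S$. Applying (4.2) to $a_0$ and then to $a$, we find for $x\in P$ that
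$$bxb^{-1}\in X\iff\sigma(axa^{-1})\in F_1\iff x\in X.$$
So $b\in B$.

Finally, let $x\in X$. By (4.2), $\sigma(a_0xa_0^{-1})\in F_1$. Since $a$ has state $\Gamma$, there is $x'\in P\cap N$ with $\sigma(ax'a^{-1})=\sigma(a_0xa_0^{-1})$. Therefore
$$a_0xb=(a_0xa_0^{-1})a\in N(ax'a^{-1})a=Nax'\subseteq NaN.\qquad∎$$

### 4.3. The spanning theorem

A *block* is a triple $(x,\mathcal C,y)$, where $x,y\in\mathcal M(G)$ and $\mathcal C$ is a polynomial ring whose variables are assigned to finitely many commuting elements of $\mathcal M(G)$. Every smooth representation is then a $\mathcal C$-module.

**Theorem 4.3.** *For every compact open subgroup $U$, there are an open subgroup $W\subseteq U$ and finitely many blocks such that:*

1. *for $n\geq1$ and $g\in G_n$, we have $e_Uge_U\in x\,\mathcal C_{\kappa n}\,y$ for one of the blocks;*
2. *for each block and all $p\in\mathcal C$, we have $e_W\,p\,y=p\,y$.*

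*Proof.* Choose an open normal subgroup $N$ of $V$ that is small enough for Lemma 2.1(3). Write $g=\omega a\omega'$ with $\|\bar a\|\le\kappa n$. Then
$$e_Uge_U=e_U\omega\,(e_Nae_N)\,\omega'e_U.$$
Let $S,P,Q$ be as in Lemma 4.1, with $a\in S$. Below, every object described as one of finitely many belongs to a finite list that does not depend on $g$ or $n$.

*Step 1: inserting two subgroups.* By Lemma 4.2, we have $a=a_0b$ with $b\in B$ and $a_0Xb\subseteq NaN$, for one of finitely many triples $(a_0,B,X)$. For each triple, choose an open normal subgroup $N'$ of $V$ inside $N\cap a_0^{-1}Na_0$.

Apply Lemma 4.2 to the cone $B^{-1}$ and the groups $Q$ and $N'$, and take inverses. For one of finitely many triples $(a_1,B',Y)$, we obtain
$$b=ca_1,\qquad c\in B',\qquad cYa_1\subseteq N'bN'.$$
Here $B'\subseteq B$ is a cone, and $Y$ is open in $Q$. For all $t\in B'$,
$$tXt^{-1}\subseteq X,\qquad t^{-1}Yt\subseteq Y.\tag{4.3}$$
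Since $X$ normalizes $N'$,
$$a_0XcYa_1\subseteq a_0N'XbN'\subseteq Na_0XbN\subseteq NaN.$$
By (2.1), it follows that
$$e_Uge_U=e_U\omega a_0\,(e_Xc)\,e_Ya_1\omega'e_U.\tag{4.4}$$
Also $\|\bar c\|\le\|\bar a\|\le\kappa n$. By (4.3), we have $e_Xte_X=e_Xt$, so the map $t\mapsto e_Xt$ is multiplicative on $B'$.

*Step 2: commuting generators.* By Lemma 4.2(1), the cone $B'$ normalizes the finite index subgroup $X_0=X\cap M_0$ of $M_0$. The group $\langle B'\rangle/X_0$ is finitely generated and has finite commutator subgroup. Each of its generators therefore has a centralizer of finite index, and so its center has finite index, say $\nu$.

Choose $t_1,\dots,t_r\in B'$ whose images in $\mathbb Z^d$ are nonzero and generate the monoid $\bar B'$. The elements $h_j=e_Xt_j^\nu$ commute. Let $\mathcal C$ be the polynomial ring on them.

Write $\bar c$ as a sum of at most $\|\bar c\|$ of the vectors $\bar t_j$, and divide the coefficients by $\nu$ with remainder. We obtain
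$$c\in X_0\,c_0\,t_1^{\nu n_1}\cdots t_r^{\nu n_r},\qquad n_1+\dots+n_r\le\kappa n,$$
where $c_0$ is one of finitely many elements of $B'$. Thus $e_Xc=e_Xc_0\,h_1^{n_1}\cdots h_r^{n_r}$. By (4.4), statement (1) holds with
$$x=e_U\omega a_0e_Xc_0,\qquad y=e_Xe_Ya_1\omega'e_U.$$

*Step 3: uniform smoothness.* The group $V=PQ$ is a finite union of two-sided translates of the compact set $XY$. So $XY$ has an interior point. Since $X\times Y$ acts transitively on $XY$, this set is open.

Choose an open normal subgroup $W$ of $V$ contained in $U$ and in each of the finitely many sets $XY$. Let $w=uv\in W$, with $u\in X$ and $v\in Y$. For $t\in B'$, (4.3) gives
$$e_X\,w\,t\,e_Y=e_X\,t\,(t^{-1}vt)\,e_Y=e_Xte_Y.$$
Now $e_W$ commutes with $e_X$, so integration over $w$ gives $e_We_Xte_Y=e_Xte_Y$. For a monomial $p\in\mathcal C$, we have $py=e_Xte_Ya_1\omega'e_U$ for some $t\in B'$. This proves (2). ∎

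## 5. Consequences of the spanning theorem

Fix a compact open subgroup $U$. Put $U_0=U$, and let $U_{k+1}$ be the subgroup $W$ that Theorem 4.3 attaches to $U_k$. The blocks attached to $U_k$ will be called the blocks of *level $k$*.

The growth at one level is controlled only by the next level. We get around this by showing that the relevant growth exponent eventually stops changing with the level.

### 5.1. Growth of smooth representations

Let $E$ be a smooth representation, and let $0\ne v\in E^U$. Write $E_v$ for the subrepresentation generated by $v$, and define
$$\gamma_k(v,n)=\dim\operatorname{span}\{e_{U_k}gv:g\in G_n\},\qquad \delta_k(v)=\max\operatorname{Kdim}(\mathcal Cyv).$$
The maximum is taken over the blocks of level $k$.

**Lemma 5.1.**

1. *We have $\gamma_k(v,n)\le\sum\dim_{\mathbb C}(\mathcal C_{\kappa n}yv)$, summed over the blocks of level $k$. In particular, $\gamma_k(v,n)=O(n^{\delta_k(v)})$.*
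2. *For each block of level $k$ there is an integer $\lambda\ge1$ with the following property. For every finite subset $F$ of the $\mathcal C$-module $\mathcal CyE_v$, there is $n_0$ such that*
$$\dim_{\mathbb C}\mathcal C_nF\le\gamma_{k+1}(v,\lambda n+n_0)\qquad\text{for all }n.$$
3. *We have $0\le\delta_k(v)\le\delta_{k+1}(v)\le d$.*

*Proof.* Since $v=e_{U_k}v$, statement (1) follows from Theorem 4.3(1).

For (2), choose $\lambda$ so that the generators of $\mathcal C$ are supported in $G_\lambda$. Choose $n_0$ with $F\subseteq\operatorname{span}G_{n_0}v$. Then $\mathcal C_nF$ lies in $\operatorname{span}G_{\lambda n+n_0}v$. By Theorem 4.3(2), it is also fixed by $U_{k+1}$. This gives the inequality.

Since $\gamma_k(v,n)\geq1$, statement (1) shows that $\delta_k(v)\ge0$. Now apply (2) with $F=\{yv\}$. Together with (1) at level $k+1$, it gives $\delta_k(v)\le\delta_{k+1}(v)$. Together with Lemma 2.1(2), it gives $\delta_k(v)\le d$, for every $k$. ∎

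**Lemma 5.2.** *Suppose that $E^U\ne0$. There are integers $k\ge1$ and $\delta\ge0$, and a nonzero vector $v\in E^U$, with the following properties.*

1. *Every nonzero $w\in E^U$ satisfies $\delta_k(w)\ge\delta_{k-1}(w)\ge\delta$.*
2. *Let $(x,\mathcal C,y)$ be a block of level $k$, and put $L=\mathcal CyE_v$. Every finitely generated submodule of $L$ has Krull dimension at most $\delta$. There are only finitely many primes $\mathfrak p$ of dimension $\delta$ with $L_{\mathfrak p}\ne0$, and each such $L_{\mathfrak p}$ has finite length.*

*Proof.* Let $m_k$ be the minimum of $\delta_k(w)$ over the nonzero vectors $w\in E^U$. By Lemma 5.1(3), this is a nondecreasing sequence in $\{0,\dots,d\}$. Choose $k\geq1$ with $m_{k-1}=m_k=m_{k+1}$, and let $\delta$ be this common value. Then (1) holds.

Choose $v$ with $\delta_{k+1}(v)=\delta$. By Lemma 5.1(1), there is a constant $C$ with $\gamma_{k+1}(v,n)\le Cn^\delta$ for $n\geq1$. By Lemma 5.1(2), every finitely generated submodule $L'\subseteq L$ satisfies
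$$\operatorname{Kdim}L'\le\delta,\qquad\mu_\delta(L')\le\delta!\,C\lambda^\delta.$$
This bound does not depend on $L'$. By (2.2), it also bounds $\sum_{\mathfrak p}\operatorname{length}(L'_{\mathfrak p})$. Since $L$ is the directed union of the modules $L'$, statement (2) follows. ∎

**Proposition 5.3.** *Let $v$ be as in Lemma 5.2. Then $\operatorname{End}_G(E_v)$ satisfies a standard identity*
$$\sum_{\tau\in\mathfrak S_\ell}\operatorname{sgn}(\tau)\,\phi_{\tau(1)}\cdots\phi_{\tau(\ell)}=0$$
*for some $\ell$.*

*Proof.* An endomorphism $\phi$ of $E_v$ commutes with $\mathcal M(G)$. So it acts on each of the modules $L$ in Lemma 5.2(2), and we obtain a homomorphism
$$\operatorname{End}_G(E_v)\longrightarrow\prod\operatorname{End}_{\mathcal C_{\mathfrak p}}(L_{\mathfrak p}).$$
The product runs over the blocks of level $k$ and the primes of dimension $\delta$ with $L_{\mathfrak p}\neq0$, so it is finite. Each $L_{\mathfrak p}$ is finitely generated over $\mathcal C_{\mathfrak p}$. Its endomorphism ring is thus a quotient of a subring of a matrix ring over $\mathcal C_{\mathfrak p}$. By the Amitsur–Levitzki theorem [10], the product satisfies a standard identity.

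It remains to show that the homomorphism is injective. Suppose that $\phi$ is in its kernel. For each block of level $k$, the module $\mathcal Cy\phi(v)=\phi(\mathcal Cyv)$ has dimension at most $\delta$, and it vanishes at every prime of dimension $\delta$. So its dimension is less than $\delta$. Since $\phi(v)\in E^U$, Lemma 5.2(1) forces $\phi(v)=0$. Hence $\phi=0$. ∎

### 5.2. First part of the proof of the Admissibility Theorem

**Proposition 5.4.** *Every irreducible smooth representation $E$ is admissible.*

*Proof.* Assume that $E^U\neq0$, and take $k,\delta,v$ from Lemma 5.2. Then $E_v=E$. Let $w_1,\dots,w_r\in E^U$ be linearly independent, and put $\mathbf w=(w_1,\dots,w_r)\in(E^{\oplus r})^U$. We bound $r$ by estimating
$$\beta=\limsup_{n\to\infty}n^{-\delta}\gamma_k(\mathbf w,n)$$
from both sides.

*Upper bound.* Consider a block of level $k$, and let $L$ be as in Lemma 5.2(2). The cyclic module $\mathcal Cy\mathbf w$ lies in $L^{\oplus r}$, so it has dimension at most $\delta$. Choose $j$ such that $\mathfrak p^jL_{\mathfrak p}=0$ for all primes $\mathfrak p$ of dimension $\delta$.

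The module $(\mathcal Cy\mathbf w)_{\mathfrak p}$ is zero when $L_{\mathfrak p}=0$. For the finitely many other primes, it is a quotient of $\mathcal C_{\mathfrak p}/\mathfrak p^j\mathcal C_{\mathfrak p}$. By (2.2), the multiplicity $\mu_\delta(\mathcal Cy\mathbf w)$ is therefore bounded independently of $r$ and $\mathbf w$. Lemma 5.1(1), applied to $E^{\oplus r}$, gives $\beta\le C'$ for a constant $C'$ independent of $r$ and $\mathbf w$.

*Lower bound.* We have $\delta_{k-1}(v)\ge\delta$. So Lemma 5.1(2) at level $k-1$ shows that
$$\varepsilon=\limsup_{n\to\infty}n^{-\delta}\gamma_k(v,n)>0.$$
By Jacobson's density theorem, $\mathcal H(G,U)\mathbf w=(E^U)^{\oplus r}$. Hence there is $n_0$ such that $\operatorname{span}G_{n_0}\mathbf w$ contains the $r$ vectors that have $v$ in one coordinate and $0$ elsewhere. It follows that $\gamma_k(\mathbf w,n+n_0)\ge r\,\gamma_k(v,n)$, and so $\beta\ge r\varepsilon$.

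Thus $r\le C'/\varepsilon$, and $E^U$ is finite-dimensional. Since $U$ was arbitrary, $E$ is admissible. ∎

### 5.3. Second part of the proof of the Admissibility Theorem

*Proof of Theorem 1.3.* It remains to treat an irreducible unitary representation $(\pi,\mathfrak H)$. Choose $U$ with $\mathfrak H^U\ne0$. The space $E=\pi(\mathcal H(G)e_U)$ is a smooth representation under left multiplication. Its space of $U$-fixed vectors is the algebra $\mathcal R=\pi(\mathcal H(G,U))$.

By Proposition 5.3, there is a nonzero $z\in\mathcal R$ such that the endomorphism ring of $E_z=\pi(\mathcal H(G))z$ satisfies a standard identity, of degree $\ell$ say. For $b\in\mathcal R$, right multiplication by $bz$ is an endomorphism of $E_z$. Reversing the order of the factors changes the standard polynomial only by a sign. Therefore
$$z\sum_{\tau\in\mathfrak S_\ell}\operatorname{sgn}(\tau)\,(b_{\tau(1)}z)\cdots(b_{\tau(\ell)}z)=0\tag{5.1}$$
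for all $b_1,\dots,b_\ell\in\mathcal R$. The left side is linear and weakly continuous in each $b_j$ separately. So (5.1) holds for all $b_j\in B(\mathfrak H^U)$.

We claim that $z$ has rank at most $\ell$. Otherwise there are $\xi_0,\dots,\xi_\ell\in\mathfrak H^U$ whose images under $z$ are linearly independent. Choose bounded operators $b_j$ with
$$b_jz\xi_j=\xi_{j-1},\qquad b_jz\xi_i=0\quad(i\ne j).$$
When (5.1) is applied to $\xi_\ell$, only the identity permutation contributes. It gives $z\xi_0=0$, a contradiction.

Now take $0\neq\xi\in z\mathfrak H$, and let $E_0=\pi(\mathcal H(G))\xi$. This is a dense smooth subrepresentation of $\mathfrak H$. If $0\ne\eta\in E_0$, then $\pi(\mathcal H(G))\eta$ is dense in $\mathfrak H$. So $z\pi(\mathcal H(G))\eta$ is dense in the finite-dimensional space $z\mathfrak H$, and therefore equal to it. In particular, the subrepresentation generated by $\eta$ contains $\xi$. Thus $E_0$ is irreducible.

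By Proposition 5.4, $E_0$ is admissible. For every compact open subgroup $U'$, the finite-dimensional space $E_0^{U'}=e_{U'}E_0$ is dense in $\mathfrak H^{U'}$. Hence $\mathfrak H$ is admissible. ∎

## 6. Examples

### 6.1. Groups acting on trees

**Proposition 6.1.** *Let $T$ be a locally finite tree with at least two ends. A closed subgroup $G\subseteq\operatorname{Aut}(T)$ that is transitive on $\partial T$ has a Cartan decomposition of rank at most one.*

*Proof.* If $G$ is compact, take $\Omega=G$ and $M=\{1\}$. Otherwise $G$ stabilizes no vertex, edge or end, so it contains a hyperbolic element $a$ by a theorem of Tits [17]. Let $o$ be a vertex on the axis of $a$. Let $\xi$ be the attracting end of $a$, and let $l$ be its translation length.

The stabilizer $K$ of $o$ is compact and open, and countably many translates of the compact set $K\xi$ cover $\partial T$. By Baire's theorem, $K\xi$ has an interior point, and so it is open. Since $\partial T$ is compact, there is a compact set $\Omega_1\subseteq G$ with $\Omega_1\xi=\partial T$. Let $R$ be the maximum of $\operatorname{dist}(o,\omega o)$ for $\omega\in\Omega_1$.

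Let $g\in G$. The vertex $go$ lies on a bi-infinite geodesic, so the segment $[o,go]$ extends to a ray. The end of this ray is $\omega\xi$ for some $\omega\in\Omega_1$. Then $\omega^{-1}go$ lies on the ray $[\omega^{-1}o,\xi)$, which stays within distance $R$ of $[o,\xi)$. Hence, for some $n\geq0$, the element $a^{-n}\omega^{-1}g$ belongs to the compact set
$$\Omega_2=\{x\in G:\operatorname{dist}(o,xo)\le R+l\}.$$
So $G=\Omega\langle a\rangle\Omega$ with $\Omega=\Omega_1\cup\Omega_2$.

Finally, $\operatorname{dist}(o,a^no)=|n|\,l$, while $\operatorname{dist}(o,go)$ is at most a constant times the word length of $g$. Thus $\langle a\rangle$ is undistorted. ∎

*Proof of Corollary 1.5.* Proposition 6.1 and Theorem 1.4 prove Nebbia's conjecture and the implication (1)⇒(2). The last paragraph of Section 3 gives (2)⇒(3), and (3)⇒(4) holds for every group. The implication (4)⇒(1) is the theorem of Caprace, Kalantar and Monod [4] quoted in the introduction. ∎

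### 6.2. Groups acting on Euclidean buildings

A group is *strongly transitive* if it is transitive on the pairs consisting of an apartment and a chamber in it.

*Proof of Corollary 1.6.* Fix an apartment and a chamber in it. Let $N$ and $I$ be their respective stabilizers in $G$. The group $I$ is compact and open. Any two chambers lie in a common apartment, so $G=INI$.

The group $N$ acts on the apartment through the full affine Weyl group. The kernel $M_0$ of this action is a closed subgroup of $I$, and so it is compact. Let $M\subseteq N$ be the preimage of the translation lattice. Then $M$ has finite index in $N$, and $M/M_0\cong\mathbb Z^d$, where $d$ is the dimension of the building.

Thus $G=\Omega M\Omega$ for a compact set $\Omega$. Apartments are isometrically embedded in the building, so $M$ is undistorted. Now apply Theorem 1.3. ∎

### 6.3. A group of quadratic growth

Let $G=\mathbb Q_p\rtimes\mathbb Q_p^\times$ and $K=\mathbb Z_p\rtimes\mathbb Z_p^\times$. The group $G$ is the stabilizer of an end in the action of $\mathrm{PGL}_2(\mathbb Q_p)$ on its tree. The $K$-orbit of a vertex is determined by two integers: its distance from the base vertex, and its height relative to the end. So $G_n$ meets $O(n^2)$ double cosets of $K$.

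Let $a\in G$ be multiplication by $p$, so that $a^{-1}Ka\supsetneq K$. The element $u=a^{-1}e_K$ of $\mathcal H(G,K)$ satisfies
$$u^*u=e_K,\qquad uu^*=e_{a^{-1}Ka}\ne e_K.$$
An isometry of a finite-dimensional space is unitary. Hence $uu^*-e_K$ vanishes in every admissible unitary representation. Irreducible unitary representations separate the points of $\mathcal H(G)$, so one of them is not admissible, and $G$ is not CCR.

Linear growth in Section 3 therefore cannot be weakened to quadratic growth. In higher rank, the commutative algebras of Theorem 4.3 supply what growth alone does not.
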